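# Approximating the Weak Fréchet Distance for Arbitrary Curves in Near Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give constant factor approximations of the weak Fréchet distance that take strongly subquadratic time on arbitrary polygonal curves in $\mathbb R^d$. For curves with $n\ge m$ edges, we obtain a $(3+\varepsilon)$-approximation in $\widetilde O(nm^{3/4})$ time. For $d\ge2$, a known reduction from Orthogonal Vectors rules out every factor below $3$, so this determines the approximation threshold of the problem, conditionally. We also show that, for every fixed $\varepsilon>0$, a constant factor can be achieved in $O(n^{1+\varepsilon})$ time. Both algorithms are deterministic, and both extend to the discrete weak Fréchet distance.

## 1 Introduction

One way to compare two curves is to move a point along each of them, from start to end, and ask how far apart the points must get. If the points may only move forward, the answer is the Fréchet distance. If they may also back up, it is the *weak Fréchet distance* of Alt and Godau [AG95], which is used, for example, in map matching [BPSW05].

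An approximation of one measure does not approximate the other. Compare a segment with the curve that traverses it forward, backward, and forward again. Their Fréchet distance is positive, while their weak Fréchet distance is zero.

**Previous results.** The weak Fréchet distance can be computed in quadratic time [HR14]. Buchin, Ophelders and Speckmann [BOS19] gave a linear time algorithm for $d=1$. For $d\ge2$, they showed that no factor below $3$ is achievable in strongly subquadratic time, unless the Orthogonal Vectors hypothesis (OVH) fails. To our knowledge, it has been open whether *any* constant factor is achievable in such time.

Much more is known about the monotone distance. Driemel, Har-Peled and Wenk [DHW12] gave a near linear time $(1+\varepsilon)$-approximation for $c$-packed curves. For arbitrary curves, Cheng, Huang and Zhang [CHZ25] obtained the first constant factor in strongly subquadratic time. It was improved to $5+\varepsilon$ by Liu and Wang [LW26], and to $3+\varepsilon$ by van der Horst and Ophelders [HO26]. Huang, Wang and Zhang [HWZ26] then obtained a constant factor in $O(n^{1+\varepsilon})$ time. These algorithms propagate reachability in one direction, and they rely on monotonicity.

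**The approach.** Our outline resembles that of [DHW12], and its last step builds on their search over approximate distances. Replace the input by a nearby curve whose free space is cheaper to handle, and pay for this with the triangle inequality. Construct only the reachable part of that free space. Then run the resulting approximate decider on a set of approximate critical values.

An arbitrary curve need not have a useful simplification. As in [CHZ25], we therefore replace a piece of one curve by a *surrogate* taken from the other curve; a related idea was used for edit distance [CDGKS18]. Comparing a curve with itself at radius $2\delta$, and seeking surrogates only for a reachable prefix, appear in [HO26]. Alternating between an index for one curve and a procedure for two curves is due to [HWZ26].

**Our results.** Without monotonicity, a surrogate is a walk that may turn around quadratically often, and a free path may enter the same region many times. Three new ingredients deal with this.

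First, we describe a path only by the growth of its bounding box. The triangle inequality applies to these boxes, and a single elimination process moves all contours of the free space across a surrogate at once. Secondly, this process does not reveal where a contour leaves a rectangle sideways. We recover a consistent answer by sorting and parity, with no loss in the approximation factor. Thirdly, we show how to attach growing boxes to the connections found by parity, so that they can serve as surrogates in a recursion.

| Factor | Running time | See |
|---|---|---|
| $1$ | quadratic | [HR14] |
| below $3$, for $d\ge2$ | not strongly subquadratic, under OVH | [BOS19] |
| $3+\varepsilon$ | $O(nm^{3/4}\log^2 n\,\log(n/\varepsilon))$ | Theorem 3.15 |
| $2^{2^{O(1/\varepsilon^3)}}$ | $O(n^{1+\varepsilon})$ | Theorem 4.6 |

*Table 1: The weak Fréchet distance of curves with $n\ge m$ edges in $\mathbb R^d$.*

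**Organization.** Section 2 collects the planar tools. Section 3 develops the decision procedure and the search, and proves the bound of $3+\varepsilon$. Section 4 gives the near linear time algorithm, and Section 5 treats the discrete distance. Section 6 lists some open questions.

## 2 Preliminaries

### 2.1 Notations and Definitions

We use the real RAM with square roots. The dimension $d$ is a constant in running times; the approximation factors do not depend on it.

A *box* $X=I\times J$ is a product of compact intervals, possibly degenerate. Its *size* is $|X|=|I|+|J|+1$. The *hull* of two boxes or intervals is the smallest one containing both. A *continuum* is a nonempty compact connected set. A set *crosses $X$ horizontally* if it contains a continuum that lies in $X$ and touches the left and right sides. Vertical crossings are defined in the same way.

We use the following standard facts, and their rotated versions.

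- **(P1)** Two continua in $X$ that join alternating pairs of boundary points intersect. In particular, a horizontal and a vertical crossing intersect. A compact set $Z$ fails to cross $X$ horizontally if and only if a polygonal path in $X\setminus Z$ crosses $X$ vertically.
- **(P2)** If a continuum $C$ meets the boundary line of a closed halfplane $H$, then so does every component of $C\cap H$. Consequently, every subinterval of the $x$-range of $C$ is the $x$-range of a subcontinuum.
- **(P3)** Every bounded sequence of continua has a subsequence that converges to a continuum in the Hausdorff metric.

A compact set $Z$ *spans* $X$ if it crosses $X$ in both directions. By (P1), exactly one component of $Z\cap X$ then touches two opposite sides, and it touches all four. We call it the *core* of $X$.

A limit of spanned boxes is spanned. The hull of two spanned boxes with intersecting cores is spanned. Finally, if $I\times Y\subseteq I\times Y'$ are both spanned, then so is every box between them. We call the passage from the first to the second *stretching*, and use the same word for the other coordinate.

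### 2.2 The Weak Fréchet Distance and the Free Space Diagram

Let $\pi$ and $\sigma$ have $n\ge m\ge1$ edges of positive length. Join them by an edge into one curve $T:[0,N]\to\mathbb R^d$ with vertices at the integers, and let $T$ be constant beyond $N$. Put
$$D(x,y)=\|T(x)-T(y)\|.$$
Let $X_0$ be the product of the parameter intervals of $\pi$ and $\sigma$. The *weak Fréchet distance* $\Delta$ is the least $\delta$ such that the lower left and upper right corners of $X_0$ are joined by a path in the *free space* $X_0\cap\{D\le\delta\}$.

The decision procedures use only two properties of $D$. It is a continuous pseudometric. In each *cell* of the integer grid, the set $\{D\le\delta\}$ is convex and of constant complexity [AG95].

It is convenient to close off a box at its top and bottom. Let $\bar y$ be the point of $J$ nearest to $y$; we call this *clamping*. The *strip* of $I\times J$ is $I\times\mathbb R$, equipped with the function
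$$D_J(x,y)=\max\{D(x,\bar y),\,|y-\bar y|\}.$$
We treat a strip as a sufficiently tall box. It consists of $I\times J$ and $O(|I|+1)$ *wall cells*, in each of which the free space is a rectangle. Note that
$$|D_J(x,y)-D_J(u,y)|\le D(x,u). \tag{1}$$
The *zone* $Z[r,R]$ is the set $\{r\le D\le R\}$. In a strip, it is defined using $D_J$.

### 2.3 Spanned Boxes and Chains

The triangle inequality holds for spanned boxes.

**Lemma 2.1.** *If $\{D\le e\}$ spans $I\times M$, and $\{r\le D_J\le R\}$ spans $M\times Y$, then $\{r-e\le D_J\le R+e\}$ spans $I\times Y$.*

*Proof.* If $M$ is a point, this follows from (1). Otherwise, fix $\eta>0$. In each box choose a polygonal path within distance $\eta$ of the core that touches all four sides. We may require that its $M$-coordinate starts at $\min M$, ends at $\max M$, and is nowhere locally constant.

The mountain climbing theorem [GPY89] states that for two such piecewise linear functions $\varphi,\psi:[0,1]\to M$, there are continuous maps $s,t:[0,1]\to[0,1]$, fixing $0$ and $1$, with $\varphi\circ s=\psi\circ t$. Traverse the two paths according to $s$ and $t$. Their other coordinates trace a path in $I\times Y$ that touches all four sides. The claim follows from (1) and (P3), as $\eta\to0$. ∎

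**Definition 2.2.** A *chain* in $Z$ from a point $z$ is a continuous, nondecreasing family of boxes $X_t$, $t\in[0,1]$, all spanned by $Z$, with $X_0=\{z\}$. A *link* is a pair of chains with the same final box. Their starting points are its *ends*.

**Lemma 2.3.** *In a chain, every core contains all earlier cores. In particular, both ends of a link lie in the core of its final box.*

*Proof.* Suppose corresponding sides of $X_s\subseteq X_t$ are at most $\eta$ apart. The nearest point projection of the core of $X_t$ onto $X_s$ touches all four sides of $X_s$, so it meets the core of $X_s$. Thus the two cores are within distance $2\eta$.

Now take any $s<t$ and subdivide $[s,t]$. For every $\eta>0$, the two cores are joined by a sequence of points of $Z\cap X_t$ with steps of length at most $2\eta$. Since $Z\cap X_t$ is compact, they lie in one of its components. ∎

The next lemma lets us group continua into components by sorting.

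**Lemma 2.4.** *Let $Z\subseteq X=[0,w]\times[0,h]$ be compact, and let $S$ be the right or the bottom side of $X$. Call a continuum in $Z$ admissible if it touches the left side and $S$. Its height is its largest $y$-coordinate.*

*(i) The heights of the admissible continua in a component of $Z$ form an interval. Different components have disjoint intervals.*

*(ii) If $S$ is the right side, an admissible component touching the bottom has the lowest interval, and one touching the top has the highest. If $S$ is the bottom side, an admissible component touching a third side has the highest interval.*

*Proof.* (i) By (P2), an admissible continuum can be enlarged to any height up to that of its component. The bounding boxes of two admissible continua of equal height agree in three of their four coordinates. By (P2), the two continua cross the smaller box in different directions, so they meet.

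(ii) The claim is clear for a component touching the top. Otherwise, the component $C$ in question touches the left, bottom and right sides. Let $E$ be admissible. If $S$ is the right side and $E$ has smaller height $y$ than $C$, then $E$ and $C$ cross $[0,w]\times[0,y]$ in different directions. If $S$ is the bottom side and $E$ is higher than $C$, then $E$ crosses the bounding box of $C$ vertically. In both cases $E\subseteq C$. ∎

### 2.4 Representing Chains

Chains are stored implicitly. A *track* is a continuous path in $\mathbb R^k$, $k=O(1)$, that is nondecreasing in every coordinate. Writing $[a,a']\times[b,b']$ as $(-a,a',-b,b')$ makes a chain a track.

A track is represented by its endpoints and a query procedure. A *query* names a coordinate and a value $v$. It asks for the first point where the coordinate is at least $v$, or for the last point where it is at most $v$. We build new tracks in three ways.

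- **(T1)** Restrict a track, drop or clamp a coordinate, or replace two coordinates by their maximum. A query needs $O(1)$ queries to the old track.
- **(T2)** *Concatenate* $k$ tracks. That is, follow them in order while keeping the coordinatewise maximum of all points seen, and fill any gaps by segments. Store the endpoints in a balanced tree with subtree maxima. A query then takes $O(\log k)$ time and **one** query to an old track. The same tree serves every contiguous subsequence.
- **(T3)** *Join* two tracks along a coordinate of each, where these coordinates have the same range. The join runs through pairs of points that agree in these coordinates. While the common value is stationary, the first track moves to its last point with that value, and only then does the second track move. To answer a query, query the track that owns the requested coordinate. Then find the first and last points of both tracks with the resulting common value. This takes $O(1)$ queries.

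## 3 The Approximation Algorithm

### 3.1 Summarizing the Free Space

**Definition 3.1.** Let $X$ be a nondegenerate box or a strip, and fix a *level* $\delta>0$. The free part of $\partial X$ is a finite union of closed arcs and isolated points. The endpoints of its maximal nondegenerate arcs are the *ports* of $X$. There are $O(|X|)$ of them, and none if all of $\partial X$ is free.

Let $0<r\le\delta\le R$ and $Z=Z[r,R]\cap X$. A *pairing* with zone $[r,R]$ is a perfect matching of the ports in which matched ports lie in the same component of $Z$. A *summary* is a pairing together with a link in $Z$ for each pair. An *$\alpha$-summary* has zone $[\delta/\alpha,\alpha\delta]$, and a $1$-summary is called *exact*.

Any such matching is allowed. It need not be the one given by the contours of the free space.

**Lemma 3.2.** *Suppose we are given $k$ links in $Z$, and the points that occur an odd number of times as an end are exactly the ports of $X$. Then a summary can be built in $O(k\log k)$ time. In particular, summaries of boxes that tile $X$, with a common level and zone, can be glued into a summary of $X$. The same holds for pairings.*

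*Proof.* Regard the links as edges of a multigraph. Decompose it into cycles and trails that match the vertices of odd degree. Concatenate the chains along each trail, in both directions, using (T2). By Lemma 2.3, each resulting box is the hull of spanned boxes whose cores intersect successively. Both directions end in the same box.

For a tiling, the free parts of the tile boundaries add up, modulo $2$ and up to finitely many points, to the free part of $\partial X$. Hence their endpoints add up modulo $2$ to the ports of $X$. ∎

**Lemma 3.3.** *An exact summary of $I\times J$, or of its strip, can be computed in $O((|I|+1)(|J|+1)\log n)$ time. For $r\le\delta\le R$, every component of $Z[r,R]\cap X$ contains an even number of ports.*

*Proof.* Consider a box inside one cell, and let $F$ be its convex free space. If $F$ has interior, the arcs of $\partial F$ between consecutive nondegenerate free boundary arcs match the ports. We have $D=\delta$ on these arcs, and the bounding boxes of their prefixes and suffixes form links with constant query time. If $F$ has no interior, there are ports only if $F$ is a segment of the boundary. Then $D=\delta$ on $F$, and $F$ provides the link.

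Now glue the cells. The parity claim follows because an exact summary matches the ports within each component. ∎

**Lemma 3.4.** *Given a pairing of $X_0$ with zone $[r,R]$, one can output, in $O(n)$ time, a correct statement "$\Delta\ge r$" or "$\Delta\le R$".*

*Proof.* Let $s$ and $t$ be the two corners to be connected. If $D\ge\delta$ at one of them, then $\Delta\ge r$. Otherwise both lie in the interior of free arcs. They split $\partial X_0$ into two halves.

If some pair has one port in each half, then by (P1) every path from $s$ to $t$ meets the zone, and $\Delta\ge r$. If not, form a graph from the free arcs and the pairs of one half. Its only vertices of odd degree are $s$ and $t$, so they are connected in $X_0\cap\{D\le R\}$. This set is a finite union of compact convex sets, so its components are path connected. Hence $\Delta\le R$. ∎

### 3.2 Replacing a Subcurve by a Surrogate

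**Definition 3.5.** An *$e$-surrogate* of an interval $I$ is a link in $\{D\le e\}$ with final box $I\times M$, having one end on the left side of this box and one on the right side.

We show that, given a surrogate, the free space of $M\times J$ can stand in for that of $I\times J$. In the next two lemmas, let $s=|M|+|J|+1$. Both constructions use $O(s)$ queries and $O(s\log n)$ additional time. A query to one of their chains costs $O(1)$ queries to the input and $O(\log n)$ time.

**Lemma 3.6.** *Let $I(t)\times M(t)$ be one chain of an $e$-surrogate, starting at $(x_0,u_0)$. Let $u_0$ split $M$ into $M^-$ and $M^+$. Suppose we have summaries of the strips of $M^-\times J$ and $M^+\times J$, with a common level and zone $[r,R]$.*

*Then for every port $(u_0,y)$ one can construct a chain from $(x_0,y)$ in the strip of $I\times J$, with zone $[r-e,R+e]$. Some of these chains are paired into links. Each of the others ends in a box with $x$-range $I$.*

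*Proof.* Write $M(t)=[u^-(t),u^+(t)]$. Each port $p$ on the line $x=u_0$ has a *left link* and a *right link*, taken from the two summaries. If $M^-$ or $M^+$ is a point, the corresponding summary is not needed, and the link is just $\{p\}$.

*Elimination.* Consider a right link with largest abscissa $u$. If $u<u^+(1)$, it *expires* at the last time $t$ with $u^+(t)=u$; otherwise it never expires. Left links are treated symmetrically. Initially all ports on the line are active. We process the expirations in order of time.

An expiring right link joins two active ports $p$ and $q$. Deactivate both, and declare them a pair. If their left links differ, concatenate the left link of $p$, the expired link, and the left link of $q$. The result is the new left link of its ends. It expires no earlier than the two old left links would have. Discard links with no active end. An expiring left link is handled symmetrically.

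The following invariant, and its mirror image, are preserved:

> At time $t$, the right link of an active port has $x$-range $[v,v']$ with $v\ge u^-(t)$ and $v'\ge u^+(t)$.

The original links form disjoint paths and cycles, and every link created is a contiguous part of one of them. Hence (T2) provides all their chains. There are $O(s)$ events.

*The chain of a port.* Let $t_p$ be the time at which $p$ is deactivated, or $1$ if it stays active. Let $\lambda^+$ and $\lambda^-$ be the chains from $p$ of its last right and left links. Cut $\lambda^+$ at its last box with right side $u^+(t_p)$, and cut $\lambda^-$ symmetrically. Take the surrogate chain up to time $t_p$. Join it with $\lambda^+$, matching $u^+$ with the right side. Join the result with $\lambda^-$, matching $u^-$ with the left side. A point of the resulting track is a triple $(t,B^+,B^-)$.

We claim that the $x$-range of $B^+$ lies in $M(t)$. This is clear if $B^+$ does not extend to the left of $u_0$. Otherwise, consider the last extension of the right link of $p$ such that $B^+$ is strictly larger than the final box $B$ of the link before that extension. Say it happened at time $t'\le t_p$.

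By the invariant, the left side of $B^+$ is at least $u^-(t')$, and the right side of $B$ is at least $u^+(t')$. Thus $u^+(t)\ge u^+(t')$. If the inequality is strict, then $t>t'$. Otherwise $B$ and $B^+$ have the same right side. The join moves from $B$ to $B^+$ only after the surrogate has exhausted this value of $u^+$, so again $t\ge t'$. Hence the left side of $B^+$ is at least $u^-(t)$, as claimed. The same argument applies to $B^-$.

The hull of $B^+$ and $B^-$ therefore has the form $M(t)\times Y$. It is spanned, because both cores contain $p$. By Lemma 2.1, the boxes $I(t)\times Y$ form a chain with the required zone. If $p$ stays active, the chain ends with $x$-range $I$.

*Pairs.* Suppose $p$ and $q$ are paired at time $t$, and their chains end with $y$-ranges $Y_p$ and $Y_q$. The cores of $M(t)\times Y_p$ and $M(t)\times Y_q$ both contain the core of the expired link. So $M(t)\times Y$ is spanned, where $Y$ is the hull of $Y_p$ and $Y_q$. By Lemma 2.1, so is $I(t)\times Y$. Stretch both chains to this box. ∎

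**Lemma 3.7.** *Suppose $I$ has an $e$-surrogate with final box $I\times M$, and let $\delta'=\alpha(\delta+e)$. From $\alpha$-summaries at level $\delta'$ of at most four boxes $M'\times J$, with $M'\subseteq M$, one can compute a summary of the strip of $I\times J$ at level $\delta$, with zone $[\delta,\alpha\delta'+e]$.*

*Proof.* Glue wall cells to the given boxes, and apply Lemma 3.6 to both chains of the surrogate. All resulting chains lie in $Z=Z[\delta,\alpha\delta'+e]$.

Consider the side $x=x_0$, and put
$$W=\{y: D_J(x_0,y)\le\delta\},\qquad W'=\{y:D_J(u_0,y)\le\delta'\}.$$
By (1), we have $W\subseteq W'$, and the closure of $\{x_0\}\times(W'\setminus W)$ consists of segments in $Z$. Turn each nondegenerate segment into a link, and do the same on the other side. Modulo $2$, the ends of these links are the ports together with the starting points of the chains.

By Lemma 3.3, every component of $Z$ therefore contains an even number of starting points. Hence it contains an even number of starting points of unpaired chains. The final cores of these chains cross the strip. Sort them by height, and pair them consecutively. By Lemma 2.4, paired cores lie in the same component. This component crosses the hull of their two boxes vertically, by (P2), so both chains can be stretched to that hull.

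Lemma 3.2, applied to all these links, gives the summary. ∎

### 3.3 Computing the Part Reachable from One Side

**Definition 3.8.** A *left sweep* of $I\times J$ with zone $[r,R]$ is a set of links in its strip, in that zone, with the following property. Every port of the left side is an end of exactly one link, and all other ends lie on the right side. Sweeps from the other three sides are defined symmetrically. A *$\beta$-sweep* at level $\delta$ has zone $[\delta/\beta,\beta\delta]$.

**Algorithm 3.9.** The input is a box $I\times J$ and a width $\mu$. The algorithm maintains a dictionary of surrogates, which is shared with other boxes. Cut $I$ at the multiples of $\mu$ into *columns*. Process the columns $I'$ from left to right.

1. If the dictionary has a surrogate of $I'$, summarize the strip of $I'\times J$ by Lemma 3.7.
2. Otherwise, summarize this strip *directly*, by a method specified later. If $|I'|=\mu$ and some link joins its two sides, clamp the $y$-coordinates of this link to $J$, and store it as a surrogate of $I'$.
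3. If no link joins the two sides of the column, stop.

Finally, glue the processed columns, and keep the links of the left ports.

The output is a left sweep, since no trail can pass a column at which the algorithm stops. As $D(x,\bar y)\le D_J(x,y)$, a link with zone $[r,R]$ is clamped to an $R$-surrogate. The running time bounds rest on the following observation.

> $(*)$ In one sweep, all but at most three of the directly summarized columns add a new surrogate to the dictionary.

The exceptions are the two partial columns and the column at which the sweep stops.

A sweep also locates the lowest crossings of a box. Translate coordinates so that $X=[0,w]\times[0,h]$. Take the chains of the left ports from bottom to top, keep only the upper right corners of their boxes, clamp to $[0,h]$, and concatenate. We call the resulting planar track the *staircase* of the sweep. Let $f(x)$ be the ordinate of its first point with abscissa $x$, or $\infty$ if there is no such point.

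**Lemma 3.10.** *Consider a left sweep with zone $[r,R]$, and let $(x,y)\in X$.*

*(i) If $f(x)<\infty$, then $\{D\le R\}$ crosses $[0,x]\times[0,f(x)]$ horizontally.*

*(ii) If $\{D<r\}$ crosses $[0,x]\times[0,y]$ horizontally, then $f(x)\le y$.*

*Proof.* For (i), clamp the core of the first box that reaches abscissa $x$.

For (ii), the set $\{D<r\}$ is open. So we may take the crossing to be a simple polygonal path that meets the two vertical sides only at its ends. An odd number of ports lie below its start. This settles the case $x=0$.

For $x>0$, the path avoids the zone and splits $[0,x]\times\mathbb R$ into a lower and an upper part. If the link of a lower port does not reach abscissa $x$, then it ends at another lower port. By parity, the chain of some lower port reaches $x$. Until this first happens, all cores involved lie in the lower part, whose ordinates are at most $y$. ∎

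### 3.4 Combining the Four Sweeps

A sweep does not tell us where a chain touches the neighboring sides. Moreover, two sweeps may use different surrogates and disagree about the free space. Nevertheless, they determine a valid pairing.

**Lemma 3.11.** *Given sweeps of $X$ from all four sides, with a common level and zone $[r,R]$, one can compute a pairing of $X$ with the same zone. This takes $O(|X|)$ queries and $O(|X|\log n)$ additional time.*

*Proof.* Let $X=[0,w]\times[0,h]$ and $Z=Z[r,R]\cap X$.

*Classes.* A port in the interior of a side has a link in the sweep from that side. If the final box of the link lies in $X$ and touches no other side, we pair its two ends. We call this a *short pair*. Otherwise we cut the chain of the port at its last box inside $X$. This box touches at least two sides. A port at a corner receives the one-point chain.

A port outside the short pairs has class H if its last box touches the left and right sides. Otherwise, it has class V if the box touches the top and bottom. Every other such port belongs to one of four *corner classes*, according to the two adjacent sides touched. By Lemma 3.3, each component of $Z$ contains an even number of classified ports.

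*Corner classes.* Sort the lower left class by height, and pair its ports consecutively, starting with the lowest. By Lemma 2.4, the ports of one component are consecutive, and a component touching a third side comes last. A component touching no third side has all its classified ports in this class, so it contributes an even number. Thus all pairs are valid. At most one port is left over, and its component touches three sides. Treat the other corners symmetrically.

*The remaining ports.* These are the ports of classes H and V, and at most four leftovers. Each lies in a component that touches two opposite sides, and each component contains an even number of them.

Suppose we know that $Z$ crosses $X$ horizontally. List the leftovers of the bottom corners, then class H by height, then the leftovers of the top corners, then class V. Pair the list consecutively. If $Z$ also crosses vertically, all these ports lie in the core of $X$, and any pairs are valid. Otherwise class V is empty, and all the components involved touch the left and right sides. Then the pairs are valid by Lemma 2.4. A known vertical crossing is handled symmetrically.

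*Finding a crossing.* A port of class H or V certifies a crossing. So suppose there is none, and that some corner class, say the lower left one, has odd size.

Color a boundary point white if it is free at level $\delta$, and black otherwise. Apart from isolated white points, the color changes exactly at the ports. Let $c_L$ be the color of the left side just above the origin, flipped once for each port of the lower left class in the interior of the left side. Define $c_B$ in the same way on the bottom side. The origin is a port exactly when the two initial colors differ. Since the class has odd size, $c_L\ne c_B$. By symmetry, assume that $c_L$ is white.

If $Z$ does not cross vertically, some path in $X\setminus Z$ crosses horizontally. We may assume that it avoids the top and bottom. By (P1), the ports of the left side below its start are those of the lower left class, together with some whole short pairs. So its start has color $c_L$, and therefore $D<r$ along the entire path. Likewise, if $Z$ does not cross horizontally, then a path with $D>R$ crosses vertically.

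Now evaluate $f(w)$ on the left sweep. If it is finite, Lemma 3.10(i) excludes the second kind of path, so $Z$ crosses horizontally. If it is infinite, Lemma 3.10(ii) excludes the first kind, so $Z$ crosses vertically. ∎

### 3.5 Searching for the Weak Fréchet Distance

A *$\gamma$-decider* receives $\delta>0$ and returns a correct statement "$\Delta\ge\delta$" or "$\Delta\le\gamma\delta$".

The distance $\Delta$ is a vertex-vertex or a vertex-edge distance, and there are too many of the latter to list. A very rough estimate suffices, however, since bisection removes an exponential error in logarithmically many steps. Let $\mathcal C$ consist of $0$, all distances $\ell$ between two vertices, and all products $\ell\sin\theta$, where $\theta$ is the angle between two edges.

**Lemma 3.12.** *If $c$ is the largest element of $\mathcal C$ with $c\le3\Delta$, then $\Delta\le2^{nm+1}c$.*

*Proof.* By convexity, there is an optimal polygonal path $z_0,\dots,z_k$, with $k\le nm$, in which consecutive points share a cell and each inner point minimizes $D$ on a cell side. Put $\eta_i=D(z_i)\le\Delta$. We have $\eta_0\le c$, so it suffices to show that $\eta_{i+1}\le2\eta_i+c$.

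This is clear if $\eta_{i+1}$ is a distance between vertices. Otherwise it is the distance from an endpoint $p$ of one edge of the shared cell to the line through the other edge. Let $\theta$ be the angle between these edges.

The point $z_i$ represents two points, one on each edge. Let $a$ be the one on the edge of $p$, and let $v$ be one that is a vertex. The component of $p-a$ orthogonal to the line has length $\omega=\|p-a\|\sin\theta$. Hence
$$\eta_{i+1}\le\eta_i+\omega\qquad\text{and}\qquad\omega\le\eta_i+\eta_{i+1}\le2\Delta .$$
The number $\|p-v\|\sin\theta\in\mathcal C$ differs from $\omega$ by at most $\eta_i$. So it is at most $3\Delta$, and thus at most $c$. This gives $\omega\le c+\eta_i$. ∎

**Lemma 3.13.** *For a constant $\gamma$ and $0<\varepsilon<1$, a $\gamma(1+\varepsilon)$-approximation of $\Delta$ can be computed with $O(\log(n/\varepsilon))$ calls to a $\gamma$-decider and $O(n\log(n/\varepsilon))$ additional time.*

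*Proof.* For $k$ points in $\mathbb R^d$, one can compute in $O(k\log k)$ time $O(k)$ positive numbers that approximate every positive pairwise distance within a factor of $2$ [DHW12, Section 3.3.3]. Apply this to the vertices, obtaining $G_1$. Apply it to the unit directions of the edges and their negatives, and add the number $1$, obtaining $G_2$.

For unit vectors $v,v'$ at angle $\theta$, we have $\sin\theta\le\min\|v\pm v'\|\le\sqrt2\sin\theta$. Put $\Gamma=2^{nm+5}$. If $\Delta>0$, then by Lemma 3.12 some product in $G_1G_2$ is within a factor $\Gamma$ of $\Delta$.

These products form a matrix with sorted rows and columns, so an entry of given rank can be selected in $O(n)$ time [FJ84]. Binary search finds consecutive products $c_1\le c_2$ with $c_1\le\Delta\le\gamma c_2$; one of them is missing if the search ends at an extreme. If $\Delta>0$, then the good product is at most $c_1$ or at least $c_2$. Hence some $c\in\{c_1,c_2\}$ satisfies $c/\Gamma\le\Delta\le\gamma\Gamma c$.

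For this $c$, the decider must answer "$\ge$" at $c/(2\gamma\Gamma)$ and "$\le$" at $2\gamma\Gamma c$. Test both candidates. If neither gives these answers, then $\Delta=0$. Otherwise, bisect with geometric means until the two ends have ratio at most $1+\varepsilon$, and return $\gamma$ times the upper end. ∎

### 3.6 The Approximate Decision Procedure

**Lemma 3.14.** *There is a $3$-decider with running time $O(nm^{3/4}\log^2n)$.*

*Proof.* Let $\mu=\lceil m^{1/4}\rceil$. Cut the parameter intervals of both curves at the multiples of $\mu^3$ into *hosts*, and at the multiples of $\mu^2$ into *pieces*. Products of pieces divide $X_0$ into $O(nm/\mu^4)$ *tiles*.

*Preprocessing.* Consider every host $A$, every piece $J\subseteq A$, and every dyadic interval $U\subseteq A$ with $1\le|U|\le\mu^2$. Compute an exact summary of $U\times J$ at level $2\delta$, gluing two halves when $|U|>1$. These boxes have total size $O(n\mu^3)$, so this takes $O(n\mu^3\log n)$ time.

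A box $M'\times J$, with $M'\subseteq A$ and $|M'|\le\mu^2$, splits into $O(\log n)$ stored boxes and at most two boxes of width below $1$. Its exact summary can therefore be assembled in $O(\mu^2\log^2n)$ time. A query descends through $O(\log n)$ concatenations, and takes $O(\log^2n)$ time.

*The algorithm.* Sweep every tile from all four sides at level $\delta$, using Algorithm 3.9 with width $\mu$. Sweeps of boxes $I\times J$ share a dictionary when their pieces $J$ lie in the same host. For the top and bottom sweeps, the two curves exchange roles. Direct summaries are computed by Lemma 3.3. Compute a pairing of each tile by Lemma 3.11, glue the pairings, and apply Lemma 3.4.

*Correctness.* Direct summaries are exact, so the dictionaries contain $\delta$-surrogates. Their intervals $M$ lie in the relevant host and have length at most $\mu^2$. Lemma 3.7 thus applies with $\alpha=1$ and $e=\delta$, and gives the zone $[\delta,3\delta]$. All later steps preserve this zone.

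*Running time.* A column with a surrogate takes $O(\mu^2\log^2n)$ time, and a sweep has $O(\mu)$ columns. A direct column takes $O(\mu^3\log n)$ time. By $(*)$, a tile costs $O(\mu^3\log^2n)$, apart from the columns that create surrogates. This happens at most once for each column and each host of the other curve, that is, $O(nm/\mu^4)$ times. The total is
$$O\big(n\mu^3\log n+(nm/\mu)\log^2n\big)=O(nm^{3/4}\log^2n).\qquad∎$$

**The Result.** Lemmas 3.13 and 3.14 give our first theorem.

**Theorem 3.15.** *Given polygonal curves in $\mathbb R^d$ with $n\ge m$ edges, and $0<\varepsilon<1$, one can deterministically $(3+\varepsilon)$-approximate their weak Fréchet distance in $O(nm^{3/4}\log^2n\,\log(n/\varepsilon))$ time.*

## 4 A Constant Factor in Near Linear Time

We now want to use the above method recursively, for both the direct columns and the preprocessing. Both need summaries, whereas Lemma 3.11 produces only a pairing. We first close this gap, at the price of a wider zone.

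### 4.1 Turning Pairs into Links

Suppose we have $\beta$-sweeps of $X=[0,w]\times[0,h]$ from all four sides, at each of the levels $\delta/(2\beta^2)$, $\delta$ and $2\beta^2\delta$. We call these the *low*, *middle* and *high* sweeps. Their three zones are disjoint. Let $Z$ be the middle zone, restricted to $X$. All three lie in $Z'=Z[r',R']$, where $r'=\delta/(2\beta^3)$ and $R'=2\beta^3\delta$.

**Lemma 4.1.** *Let $Z$ span $[0,x_1]\times[0,y_1]$, and let $C$ be the component of $Z$ containing its core. Let $x_2\ge x_1$ lie in the $x$-range of $C$. Then the box can be grown continuously inside $X$, through boxes spanned by $Z'$, to a box $[0,x_2]\times[0,y_2]$. A query to this track costs $O(1)$ queries to staircases.*

*Proof.* Let $f$ be the function of Lemma 3.10 for the high left sweep. Let $g(x)$ be the ordinate of the last point with abscissa at most $x$ on the staircase of the low bottom sweep, or $0$ if there is none. Put
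$$y(x)=\max\{y_1,f(x),g(x)\}.$$
We show that $Z'$ spans $B=[0,x]\times[0,y(x)]$ for every $x\in[x_1,x_2]$.

Consider the component of $C\cap([0,x]\times[0,h])$ that contains the given core. By (P2), its bounding box is $[0,x]\times[0,y^*]$ for some $y^*\ge y_1$. On this component, $D$ is below the high zone, so $f(x)\le y^*$ by Lemma 3.10(ii). If $g(x)>y^*$, then Lemma 3.10(i) for the low bottom sweep gives a vertical crossing of $[0,x]\times[0,g(x)]$ with $D\le\delta/(2\beta)$. This crossing would meet $C$, which is impossible. Hence $y(x)\le y^*$, and $Z$ crosses $B$ vertically.

If $y(x)=y^*$, we are done. Otherwise, suppose that $Z'$ does not cross $B$ horizontally. Then some path crosses $B$ vertically with $D>R'$ throughout, or with $D<r'$ throughout. The first case contradicts Lemma 3.10(i), since $f(x)\le y(x)$. In the second case the path can be extended slightly upward. Lemma 3.10(ii) for the low bottom sweep then gives $g(x)>y(x)$, a contradiction.

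The function $y$ is nondecreasing. Its one-sided limits also give spanned boxes, so its jumps can be filled by stretching. The same applies to the initial step from $y_1$ to $y(x_1)$. To represent the resulting track, extend the second staircase to the completed graph of $g$ on $[0,w]$. Restrict both staircases to $[x_1,x_2]$, join them along the abscissa, and take the maximum of the ordinates and $y_1$. Prepend the initial stretch, and stop at $(x_2,y(x_2))$. ∎

**Lemma 4.2.** *From these twelve sweeps one can compute a $2\beta^3$-summary of $X$ at level $\delta$, with $O(|X|)$ queries and $O(|X|\log n)$ additional time. A query to the summary costs $O(1)$ queries to the sweeps and $O(\log n)$ time.*

*Proof.* Apply Lemma 3.11 to the middle sweeps. The short pairs already have links. Any other pair has two chains whose final cores lie in one component $C$ of $Z$. We extend them to a common box, using Lemma 4.1 and its symmetric versions.

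If both ports belong to the same corner class, grow the narrower box to the width of the other. The two boxes are then nested and have the same $x$-range, so the smaller can be stretched to the larger.

Otherwise, the two boxes together touch two opposite sides of $X$, say the left and the right. Then $C$ has full $x$-range. Grow each box to full width. For a corner class, use Lemma 4.1. For a box of full height, $X$ itself is spanned, and we stretch to $X$.

We now have two boxes of full width. By Lemma 2.3, their cores lie in one component of $Z'\cap X$. By (P2) their hull is spanned, and we stretch both boxes to it. ∎

### 4.2 The Recursive Algorithm

Fix an integer $L\ge1$. Constants in running times may depend on $L$. Let $K=\lceil N^{1/L^2}\rceil$. For $0\le j\le L$, a *$j$-block* is an interval between consecutive multiples of $K^{jL}$. The first $L$-block contains $[0,N]$ and has length $O(N)$.

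**Algorithm 4.3.** Each of the following procedures receives a box $X=I\times J$ and a level, and returns a summary.

- $\mathrm{index}_j$ requires $I$ and $J$ to lie in the same $j$-block. For $j=0$, it uses Lemma 3.3. For $j\ge1$, it cuts $X$ along the $(j-1)$-blocks. On each part it calls $\mathrm{cross}_{j-1,i}$, where $i\ge0$ is least such that both sides of the part have length at most $K^i$. It then glues the results. The summary of a product of two whole $(j-1)$-blocks is computed only once per level, and is stored.

- $\mathrm{cross}_{j,i}$, for $j<L$ and $0\le i\le jL$, requires $I$ and $J$ to have length at most $K^i$, and to lie in $j$-blocks $A'$ and $A$ of a common $(j+1)$-block. For $i=0$, it uses Lemma 3.3. For $i\ge1$, it computes twelve sweeps by Algorithm 3.9, with width $K^{i-1}$, and applies Lemma 4.2. A column is summarized directly by cutting it into at most $K$ boxes, calling $\mathrm{cross}_{j,i-1}$ on them, and gluing these with the wall cells. The summaries required by Lemma 3.7 are obtained from $\mathrm{index}_j$. There is one dictionary for each choice of $j$, $i$, the two blocks, the axis of the sweep, and its level.

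The calls to $\mathrm{index}_j$ are legal. Indeed, in a left or right sweep, both $J$ and the interval $M$ of a stored surrogate lie in $A$. The other sweeps are symmetric. Note also that $|M|\le K^i$.

#### 4.2.1 Correctness

**Lemma 4.4.** *The parameters can be chosen so that $\mathrm{index}_L(X_0)$ returns an $\alpha$-summary with $\alpha=2^{2^{O(L^3)}}$. Only $O(1)$ distinct levels occur, and every query takes $O(\log n)$ time.*

*Proof.* List the $O(L^3)$ procedures by increasing $j$. For each $j$, put $\mathrm{index}_j$ first, followed by $\mathrm{cross}_{j,i}$ in order of $i$. Every procedure calls only earlier ones.

Suppose all earlier procedures return $\alpha$-summaries. Gluing preserves this. In a sweep at level $\delta$, the stored surrogates have $e=\alpha\delta$. So Lemma 3.7 gives a zone with lower end $\delta$ and upper end
$$\alpha^2(1+\alpha)\delta+\alpha\delta\le3\alpha^3\delta .$$
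We may therefore take $\beta=3\alpha^3$, and Lemma 4.2 returns a $54\alpha^9$-summary. Iterating from $\alpha=1$ proves the first claim.

Each procedure makes calls at $O(1)$ fixed multiples of its own level, which bounds the number of levels. A query to its output costs $O(\log n)$ time and $O(1)$ queries to outputs of earlier procedures. Since there are $O(1)$ procedures, the query bound follows. ∎

#### 4.2.2 Running Time

**Lemma 4.5.** *The call $\mathrm{index}_L(X_0)$ takes $O(n^{1+4/L}\log n)$ time.*

*Proof.* Let $S_j$ be the total size of all boxes passed to $\mathrm{index}_j$. Then $S_L=O(N)$. Fix $j<L$, and put $U=S_{j+1}+K^LN$.

First consider the calls made by $\mathrm{index}_{j+1}$. The parts of a box $X$ that are not products of whole blocks lie along its boundary, and have total size $O(|X|)$. The products of whole blocks are computed once per level, and have total size $O(K^LN)$. So these calls have total size $O(U)$.

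Give weight $K^i$ to a call of $\mathrm{cross}_{j,i}$, and let $W_i$ be the total weight of these calls. By the choice of $i$, the calls made by $\mathrm{index}_{j+1}$ have total weight $O(KU)$.

A direct column in $\mathrm{cross}_{j,i}$ generates calls of total weight at most $K^i$. By $(*)$, each call has $O(1)$ direct columns that do not create a surrogate. There are $O(N/K^{i-1})$ full columns, and each occurs in $O(K^L)$ dictionaries. Thus the columns that create surrogates generate total weight $O(K^{L+1}N)=O(KU)$. It follows that
$$W_{jL}=O(KU)\qquad\text{and}\qquad W_{i-1}=O(W_i+KU).$$
As $i\le L^2$, we get $W_i=O(KU)$ for all $i$.

A call of $\mathrm{cross}_{j,i}$ passes $O(K)$ boxes of size $O(K^i)$ to $\mathrm{index}_j$. Hence
$$S_j=O(K^2U)=O\big(K^2(S_{j+1}+K^LN)\big),$$
and by induction both $S_j$ and $K^2U$ are $O(K^{3L}N)$.

Excluding recursive calls, $\mathrm{cross}_{j,i}$ takes $O(K^{i+1}\log n)$ time per call, which sums to $O(K^2U\log n)$. The procedure $\mathrm{index}_j$ glues $O(K^L|X|)$ links per call. The total time is therefore $O(K^{4L}N\log n)=O(n^{1+4/L}\log n)$. ∎

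**The Result.** By Lemma 3.4, an $\alpha$-summary of $X_0$ at level $\alpha\delta$ gives an $\alpha^2$-decider. Take $L=\lceil5/\varepsilon\rceil$ and apply Lemma 3.13.

**Theorem 4.6.** *For every fixed $0<\varepsilon<1$, the weak Fréchet distance of two polygonal curves in $\mathbb R^d$ with at most $n$ edges can be approximated deterministically within a factor $2^{2^{O(1/\varepsilon^3)}}$ in $O(n^{1+\varepsilon})$ time.*

## 5 Extension to the Discrete Weak Fréchet Distance

In the discrete variant, we walk from the first pair of vertices to the last pair. Each step changes each of the two indices by at most one. Let $\Delta'$ be the minimum, over such walks, of the largest distance between paired vertices.

**Theorem 5.1.** *For fixed $\varepsilon$, Theorems 3.15 and 4.6 also hold for $\Delta'$.*

*Proof.* Let $p=\lceil1/\varepsilon\rceil$. For an integer $i$ and $s\in[0,1]$, let $T(i+s)$ be the probability measure with mass $1-s$ at vertex $i$ and mass $s$ at vertex $i+1$. Let $D$ be the $p$-Wasserstein distance between these measures. Thus $D^p$ is the minimum, over all couplings, of the expected $p$th power of the distance.

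This $D$ is a continuous pseudometric. In a cell, $D^p$ is the value of a linear program of constant size whose right hand side is affine in $(x,y)$. So the free space of a cell is a convex polygon of constant complexity, and both deciders apply to $D$. Let $\Delta$ be the weak distance that $D$ defines.

Interpolating a discrete walk linearly shows that $\Delta\le\Delta'$. Conversely, take an optimal path for $D$ and the sequence of cell sides it passes through. On a cell side, one measure is a single vertex, and the other has mass at least $1/2$ at some vertex. These two vertices are within distance $2^{1/p}\Delta$. Consecutive pairs obtained in this way are corners of a common cell, so they form a discrete walk. Hence $\Delta'\le2^{1/p}\Delta$.

A $\gamma$-decider for $\Delta$ is therefore a $2^{1/p}\gamma$-decider for $\Delta'$. Since $\Delta'$ is a distance between two vertices, the search of Lemma 3.13 applies with $G_2=\{1\}$. Rescaling $\varepsilon$ completes the proof. ∎

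## 6 Conclusions

The weak Fréchet distance of arbitrary curves admits a constant factor approximation in near linear time, and a factor of $3+\varepsilon$ in strongly subquadratic time. The algorithms return a value. They certify connectivity through growing boxes and parity, and never write down a traversal of the curves.

**Lower bound.** Together with [BOS19], Theorem 3.15 shows that, under OVH and for $d\ge2$, the threshold for strongly subquadratic approximation is exactly $3$. We do not know whether the factor $3$ itself is achievable. It is also open whether our $\widetilde O(nm^{3/4})$ bound can be lowered to the $\widetilde O(nm^{2/3})$ known for the monotone distance [HO26], and how far the constant in Theorem 4.6 can be reduced.
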